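\documentclass[onecolumn,aps,prl]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}
\title{The exact phase boundary of Focused Metropolis Search\\ on random $K$-satisfiability at large $K$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Focused Metropolis Search (FMS) is a non-equilibrium process that solves random $K$-satisfiability remarkably well. Its theories, the cavity master equation and its successors, rest on closure approximations and locate the phase boundary numerically. In this paper we give a theory that needs no closure assumption, and prove that it is exact for large $K$. At clause density $c\,2^K/K$ and noise $\eta\in(0,1)$ the energy follows a single differential equation. The phase boundary is the curve $1+(c\eta-1)e^{c\eta}=\eta$. Below it FMS finds a solution in linear time, and above it FMS needs exponential time. We also prove that with small noise FMS works in linear time up to density $(1-\epsilon)2^K\ln K/K$. To leading order this is the clustering threshold, and the highest density known to be reached by any polynomial algorithm.
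\end{abstract}
\maketitle

\section{Introduction}
An instance of random $K$-satisfiability ($K$-SAT) has $N$ Boolean variables and about $\alpha N$ random clauses of length $K$. Solving it means finding a zero-energy state of a diluted spin glass. For large $K$ such states exist up to $\alpha\approx2^K\ln2$, but all known efficient algorithms stop much earlier. The purpose-built algorithm Fix reaches $(1-o(1))2^K\ln K/K$~\cite{Fix}. The reconstruction threshold, which the cavity method identifies with clustering, has the same leading order~\cite{WYYZ1}. Very recently it was reached, in time $O(N^{12})$, by Glauber dynamics kept near equilibrium while clauses are added one by one~\cite{WYYZ2}.

The local search methods used in practice are of another kind. They are ``focused'': they only touch variables in violated clauses, and so break detailed balance. The simplest is the pure random walk~\cite{Papa}, which flips a random variable of a random violated clause. Focused Metropolis Search (FMS) submits the same proposal to a Metropolis test with noise $\eta$. In experiments on 3-SAT this raises the limit of linear-time behavior from $\alpha\approx2.7$ to about $4.2$~\cite{SM,Seitz}, and FMS also performs well on 4-SAT~\cite{Alava}.

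The theory of these processes is mostly approximate. Semerjian and Monasson~\cite{SM} and Barthel, Hartmann and Weigt~\cite{BHW} wrote rate equations for the random walk, which put its threshold near $2^K/K$. Aurell, Dom\'{\i}nguez, Machado and Mulet~\cite{ADMM} applied the cavity master equation (CME)~\cite{CME} to FMS on 3-SAT. They reproduced the energy curves away from the phase boundary, and the qualitative shape of that boundary. The most accurate description to date is the conditional dynamic approximation of Machado, Gonz\'alez-Garc\'{\i}a and Mulet~\cite{CDA}. Both theories of FMS integrate $O(N)$ coupled equations, have no error bound, and give a boundary displaced from the observed one. The rigorous results known to us concern the pure random walk. For large $K$ it works up to $2^K/(25K)$~\cite{CF}, and needs exponential time beyond a constant times $2^K\ln^2K/K$~\cite{CHH}.

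Here we solve the problem studied in~\cite{ADMM} in the limit of large $K$. We obtain the energy curve and the phase boundary of FMS in closed form, with proofs. The statements concern the time needed to reach an actual solution, and hence include the removal of the last $o(N)$ violated clauses, which equations for densities do not see. They show that the Metropolis test takes focused search a factor of order $\ln K$ beyond the guarantee of~\cite{CF}.

\section{Dynamic cavity method applied to random $K$-SAT}
Each clause has $K$ \emph{slots}, filled with distinct uniformly random variables with independent uniform signs. The number of clauses is Poisson with mean $\alpha N$, and we set
\[
c=K\alpha/2^K .
\]
``With high probability'' (w.h.p.) means with probability $1-O(1/N)$ as $N\to\infty$, the other parameters being fixed. By conditioning, our theorems also hold for exactly $\lfloor\alpha N\rfloor$ clauses, with probability $1-O(N^{-1/2})$.

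For an assignment $\sigma$ let $E$ be the number of violated clauses, and $u_i$ the number of them that contain variable $i$. We say that $i$ \emph{supports} a clause if it provides the only true literal, and let $s_i$ be the number of such clauses. Flipping $i$ changes $E$ by $s_i-u_i$. FMS starts from an assignment $\sigma_0$ independent of the formula. In one step it picks a violated clause and a variable $i$ in it, both uniformly, and flips $i$ with probability $f(s_i-u_i)$, where
\[
f(d)=\min(1,\eta^d).
\]
We also use continuous time, in which every violated clause is picked at rate one. Variable $i$ then flips at rate $u_if(s_i-u_i)/K$.

At a fixed assignment $s_i$ is distributed as $S$, which throughout denotes a Poisson variable of mean $c$. The dynamics biases this law, and the bias can be bounded without any closure. Let $\mathcal F_t$ consist of the trajectory up to time $t$ and of the clauses violated along it. Put $Q_i(t)=K^{-1}\int_0^tu_i\,dt'$.

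\begin{lemma}\label{cavity}
If $i$ has not flipped up to time $t$, then for all $s$
\[
e^{-Q_i(t)}\,\Prob(S=s)\le\Prob(s_i(t)=s\mid\mathcal F_t)\le e^{Q_i(t)}\,\Prob(S=s).
\]
\end{lemma}
\begin{proof}
Given the formula, the likelihood of a trajectory is the product of the rates of its jumps, times $\prod_jW_j$ with
\[
W_j=\exp\Big[-\frac1K\int_0^tu_jf(s_j-u_j)\,dt'\Big].
\]
The rates of the realized jumps, and all the $u_j$, depend only on clauses violated along the trajectory. Consider the possible clauses that $i$ supports at some time up to $t$. Their literal of $i$ has been true throughout, so they have never been violated nor supported by another variable. They therefore enter the likelihood only through $W_i$, and they determine $s_i$ on $[0,t]$. By Bayes' rule their conditional law is the original Poisson law reweighted by $W_i$. Finally $e^{-Q_i}\le W_i\le1$.
\end{proof}

For large $K$ most variables have small $Q_i$, so the natural first step is to average over $S$. Define
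\[
h(x)=1+(x-1)e^x=\sum_{s\ge2}\frac{(s-1)x^s}{s!}.
\]
For $u_i=1$ the mean energy change is then
\begin{equation}\label{psi}
\Ex[(S-1)f(S-1)]=e^{-c}\big[h(c\eta)/\eta-1\big].
\end{equation}
For general $u\ge1$ put $p_u=\Prob(S<u)$. Since $\Prob(S=u+d)\le\Prob(S=u-1)\,c^{d+1}/(d+1)!$ for $d\ge0$,
\begin{equation}\label{allu}
\Ex[(S-u)^+f(S-u)]\le\frac{h(c\eta)}{\eta}\,p_u,\qquad
\Ex f(S-u)\le\Big(1+\frac{e^{c\eta}-1}{\eta}\Big)p_u .
\end{equation}
These averages do not yet prove anything about the algorithm. Rare groups of clauses could trap the search for a long time, and in an exponentially long run every variable may flip many times. Both problems are dealt with in the Supplemental Material, which contains the proofs of the three theorems below.

\section{Results}
We begin with the solution process. Let $y(\tau)$ solve
\begin{equation}\label{ode}
\dot y=g(y)\equiv\Ex\big[(S-U_y-1)\,f(S-U_y-1)\big],\qquad y(0)=c,
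\end{equation}
where $U_y$ is Poisson with mean $y$ and independent of $S$. This is the counterpart for FMS of the rate equations of~\cite{SM,BHW}, where Poisson statistics is an approximation.

\begin{theorem}[Energy]\label{energy}
Fix $c>0$, $\eta\in(0,1)$, $\delta>0$ and $\tau_0$ such that $y>0$ on $[0,\tau_0]$. For all large $K$, w.h.p.\ the energy $E_n$ after $n$ steps satisfies
\[
\big|KE_n/N-y(Kn/N)\big|\le\delta\qquad\text{for all }n\le\tau_0N/K .
\]
\end{theorem}

Define $c_*(\eta)$ as the unique positive root of
\begin{equation}\label{boundary}
1+(c_*\eta-1)\,e^{c_*\eta}=\eta .
\end{equation}
For $c<c_*$, Eq.~\eqref{allu} gives $g<0$ everywhere, and $y$ reaches zero in finite time. For $c>c_*$, Eq.~\eqref{psi} gives $g(0)>0$, and $y$ stays away from zero. Our main result is that this is the true phase boundary of the algorithm.

\begin{theorem}[Phase boundary]\label{phase}
Fix $c>0$ and $\eta\in(0,1)$, and let $K$ be large enough.

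(a) If $c<c_*(\eta)$, then w.h.p.\ FMS finds a solution within $N$ steps.

(b) If $c>c_*(\eta)$, then there is $b=b(c,\eta,K)>0$ such that w.h.p.\ FMS finds no solution within $e^{bN}$ steps.
\end{theorem}

The function $c_*$ is decreasing. It tends to $1$ as $\eta\to1$, in agreement with the prediction of~\cite{SM,BHW} for the pure random walk. As $\eta\to0$ it diverges like $\sqrt{2/\eta}$. One may then ask how far the linear-time phase extends when the noise is lowered with $K$.

\begin{theorem}[Small noise]\label{linear}
Fix $0<\epsilon\le1/2$ and let $K\ge K_0(\epsilon)$. If $1/K\le\eta\le1-\epsilon$ and
\[
c\le(1-\epsilon)\min\{c_*(\eta),\ln K\},
\]
then w.h.p.\ FMS finds a solution within $N$ steps.
\end{theorem}

This contains Theorem~\ref{phase}(a). For $1/K\le\eta\le1/\ln^2K$ the minimum equals $\ln K$. With any such noise, FMS therefore solves random $K$-SAT in linear time for all $\alpha\le(1-\epsilon)2^K\ln K/K$.

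\section{Discussion}
At large $K$ the phase boundary of FMS has a simple meaning. An accepted flip repairs one isolated violated clause and creates a random number of new ones. Eq.~\eqref{boundary} says that this branching process is critical. At fixed noise the transition lies a factor of order $\ln K$ below clustering, and its position depends on $\eta$. The observation that focused search has a phase diagram of its own, unrelated to that of the Gibbs measure~\cite{SM,ADMM}, is thus a theorem in this limit.

The results are asymptotic in $K$. They give no numerical prediction for $K=3$, where the closures of~\cite{ADMM,CDA} remain the available tools. The exponential bound is proved for fixed $c$ and $\eta$ only. We have not treated $\eta<1/K$ or $c>(1-\epsilon)\ln K$, which is where one would look for the low-noise branch of the boundary seen in~\cite{ADMM}. Theorem~\ref{linear} matches the density of~\cite{Fix,WYYZ2} to leading order but does not exceed it. Whether FMS passes the clustering threshold at large $K$, as it does in experiments at $K=3$, depends on lower-order terms and remains open.

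\section{Supplemental Material}
Throughout, $K$ is large, $c\le\ln K$, and $N$ is large given $K$. We use the inequalities of Hoeffding, Azuma and McDiarmid~\cite{McD}. We also use the Mecke formula~\cite{LP}. It states that the expected sum of a non-negative functional over ordered $n$-tuples of distinct clauses is $(\alpha N)^n$ times its expectation at $n$ independent uniform clauses added to the formula.

\subsection{A. Expansion}
\begin{lemma}\label{expand}
Fix $\gamma>0$. For large $K$, w.h.p.\ any $n\le NK^{-11/10}$ clauses contain at least $(1-\gamma)Kn$ variables. Hence at most $2\gamma Kn$ of their slots hold a variable that occurs more than once among them.
\end{lemma}
\begin{proof}
Otherwise more than $\gamma Kn$ slots repeat an earlier variable. Each does so with conditional probability at most $w=2Kn/N\le2K^{-1/10}$. The expected number of such families is at most
\[
[e\alpha(N/n)2^Kw^{\gamma K}]^n=[2ec\,4^Kw^{\gamma K-1}]^n\le w^{\gamma Kn/2},
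\]
and the sum over $n$ is $O(1/N)$.
\end{proof}

\subsection{B. The clauses met by the search}
Set
\[
\Lambda=K^{\epsilon/20},\qquad F_{\max}=\lfloor\Lambda N/K\rfloor,\qquad v=\lfloor N/K^3\rfloor,\qquad n_0=2c\Lambda N/K .
\]
Note that $\Lambda$ exceeds any fixed power of $\ln K$. In this subsection the run is stopped after at most $F_{\max}$ flips.

We realize continuous time as follows. Each slot has a \emph{clock}, a Poisson process of intensity $1/K$ on $[0,\infty)\times[0,1]$. A point $(\ell,\xi)$ \emph{rings} when the clause has been violated for a total time $\ell$. The variable $i$ of the slot is then proposed, and it is flipped if $\xi\le f(s_i-u_i)$.

Each slot also has an independent \emph{coin}, equal to $1$ with probability $e^{-c}$. If the first ring of a slot is the first proposal of its variable $i$ in the whole run, we call the slot \emph{lucky} when $s_i=0$ at that moment. Any other slot that has rung is called lucky when its coin is $1$.

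The next lemma says that, although the formula has about $2^KN$ clauses, those met by the search can be counted as if there were only $n_0$.

\begin{lemma}\label{plant}
Fix $n\le N/K$ and sets $J_1,\dots,J_n$ of slot positions, called pinned. Let $G(a_1,\dots,a_n)\ge0$ depend on $n$ distinct clauses, the formula, the clocks and the set of lucky slots. Suppose that $G=0$ unless, for each $j$, the literals of $a_j$ outside $J_j$ are all false at some visited assignment. Suppose also that $G\le G'$, where $G'$ depends only on the pinned variables, clocks and coins of $a_1,\dots,a_n$. Then
\[
\Ex\sum_{a_1,\dots,a_n}G\le n_0^n\,2^{\sum_j|J_j|}\,\Ex G',
\]
where on the right the $n$ clauses are independent and uniform.

In checking $G\le G'$ one may assume that, among the slots of $a_1,\dots,a_n$ that have rung, every lucky slot has coin $1$ and at most $n$ slots with coin $1$ are not lucky.
\end{lemma}
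\begin{proof}
By the Mecke formula we plant $n$ uniform clauses in an independent Poisson background. We generate the background as the run proceeds. At the start, and at each proposal, we reveal the background clauses violated by the initial or proposed assignment.

At the first proposal of $i$, all earlier visited or proposed assignments gave $i$ its initial value. So no clause supported by $i$ has been examined, and with conditional probability $e^{-c}$ the background contains none. If the ringing slot is planted, we let its coin, unread so far, decide this event. This does not change the joint law of the arguments of $G$. With coin $1$ the slot is then lucky unless $i$ supports a planted clause. A clause can play this role only once: if it is supported by $i$, every other unflipped variable in it has a false literal, and cannot support it before flipping. This proves the last assertion.

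Now condition on the pinned literals, on the planted clocks and coins, and on the remaining random numbers used to generate the background. The unpinned parts $Y_1,\dots,Y_n$ are still independent and uniform. We simulate the run while keeping them hidden. To \emph{test} an assignment means to reveal every hidden $Y_j$ that is entirely false there. Test number $0$ is at $\sigma_0$.

At a ring, first decide the move using only the background and the revealed clauses. A rejection is final, because hidden clauses are currently satisfied and can only increase $s_i$. Otherwise test the proposed assignment, and decide again. Clauses that remain hidden are satisfied both before and after the move, so the simulation is exact. Each such test gives a flip or reveals a clause. Hence there are at most $F_{\max}+n$ of them.

Fix the number $t_j$ of the test at which each $Y_j$ is to be revealed. The assignment used in test $t_j$ is then a function of those $Y_l$ with $t_l<t_j$. The part $Y_j$ must be false there. If $t_j\ge1$ it must also contain the proposed variable, since the current assignment was tested earlier. This has probability at most $2^{|J_j|-K}$ for $t_j=0$, and at most $2^{|J_j|-K}K/N$ otherwise. Integrate the $Y_j$ in decreasing order of $t_j$, and sum over the $t_j$. The probability that all are revealed is at most
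\[
\prod_j2^{|J_j|-K}\big[1+(F_{\max}+n)K/N\big]\le\prod_j2^{|J_j|-K}\,2\Lambda .
\]
Multiplying by $(\alpha N)^n$ gives the claim.
\end{proof}

Let $d(i)$ count the clauses that contain $i$ and whose other literals are all false at some visited assignment. It bounds $u_i$ and $s_i$ at all times, and also the number of clauses containing $i$ that are ever violated.

\begin{lemma}\label{degree}
W.h.p.\ every set $V$ of variables satisfies $\sum_{i\in V}d(i)\le2\Lambda^2\max(|V|,v)$. Moreover, fewer than $v$ variables have $d(i)>2\Lambda^2$, and the sum of $d(i)^3$ over them is at most $N/K^2$.
\end{lemma}
\begin{proof}
Fix $V$ with $|V|=j\le v$, and let $r=\lceil j\Lambda^2+2j\ln(eN/j)\rceil\le N/K$. If $\sum_Vd(i)\ge r$, we can choose $r$ slots that contribute to this sum. Pin them. By Lemma~\ref{plant}, the expected number of choices is at most the coefficient of $z^r$ in
\[
\exp\big\{n_0[(1+2zj/N)^K-1]\big\}.
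\]
Taking $z=e$ bounds it by $e^{-r+8ec\Lambda j}\le(eN/j)^{-2j}$. The sum over $V$ and $j$ is $O(1/N)$.

Thus w.h.p.\ the mean of the $j$ largest $d(i)$ is at most $\Lambda^2+2\ln(eN/j)$ for every $j\le v$. For $j=v$ this is at most $2\Lambda^2$, which gives the first two claims. The sum of cubes is at most $\sum_{j\le v}[\Lambda^2+2\ln(eN/j)]^3=O(\Lambda^6v)$.
\end{proof}

\subsection{C. Traps}
Assume the hypotheses of Theorem~\ref{linear}. Put $\mu=\Lambda^{-10}$, $L=\mu K$ and $k_{\max}=\lfloor v/K\rfloor$. Let $\ell_a$ be the total time for which clause $a$ has been violated. Stop at the first time $T$ at which $E=0$, or $F_{\max}$ flips have been made, or at least $k_{\max}$ clauses have $\ell_a\ge L$.

At time $T$ call the clauses with $\ell_a\ge L$ \emph{heavy}. If a tie gives more than $k_{\max}$ of them, drop clauses with $\ell_a=L$ until $k_{\max}$ remain. The other clauses that have been violated are \emph{light}, and have $\ell_a\le L$. The idea of isolating a few exceptional clauses and treating them by expansion comes from the analysis of the random walk in~\cite{CF}. Here the moves that would release them may be rejected, so we need a bound that allows for energy barriers.

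\begin{lemma}\label{trap}
W.h.p.\ $\sum_{a\ \mathrm{heavy}}\ell_a\le N/K^5$.
\end{lemma}
\begin{proof}
We work on the event $\mathcal G$ that the conclusions of Lemma~\ref{expand}, with $\gamma=1/4$, and of Lemma~\ref{degree} hold. Join two heavy clauses if they share a variable. We bound the time spent in a connected component by a weight, and then count weighted components.

\emph{Step 1: the weight.} For a slot $\omega$ let $\rho_\omega$ be the number of its clock points with $\ell\le L$. It is Poisson with mean $\mu$. Let $d'(i)$ be $d(i)$ plus the sum of $\rho_\omega$ over the slots of $i$ in the non-heavy clauses counted by $d(i)$.

Let $\Gamma_a\ge1$ be the least number with the following two properties. First, for every $\ell$ the clocks of $a$ have at most $\Gamma_a(1+\ell)$ points up to time $\ell$. Second, for every slot of $a$ and all integers $d\ge0$, $n\ge1$, the $n$th point with $\xi\le\eta^d$ comes by time $\Gamma_an(2/\eta)^d$.

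A unit Poisson process ever exceeds $t(1+\ell)$ with probability at most $e^{-t}$, for $t\ge2$. A sum of $n$ unit exponentials exceeds $tn$ with probability at most $e^{-tn/4}$, for $t\ge3$. Summing over slots, $n$ and $d$ gives $\Prob(\Gamma_a>t)=O(Ke^{-t/(4K)})$ for $t\ge3K$. Hence $\Ex\Gamma_a^{16}\le K^{O(1)}$.

For a component $C$ with variable set $V(C)$ we claim that
\begin{equation}\label{weight}
\sum_{a\in C}\ell_a\le w(C)\equiv(4/\eta)^{\frac2K\sum_{i\in V(C)}d'(i)}\prod_{a\in C}4\Gamma_a^2 .
\end{equation}
By repeated use of Lemma~\ref{expand}, order $C$ as $a_1,a_2,\dots$ so that each $a_j$ has at least $K/2$ variables that occur in no later clause. Among these let $i_j$ minimize $d'$. The sets of candidates are disjoint, so $\sum_jd'(i_j)\le\frac2K\sum_{V(C)}d'(i)$. Put $R_j=1+\sum_{l\le j}\Gamma_{a_l}(1+\ell_{a_l})$.

Between two flips of $i_j$ by $a_j$, another clause must flip it back. That clause is light, or is one of $a_1,\dots,a_{j-1}$. So $a_j$ flips $i_j$ at most $d'(i_j)+R_{j-1}$ times. On the other hand, every ring of this slot with $\xi\le\eta^{d'(i_j)}$ is accepted. Therefore
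\[
\ell_{a_j}\le\Gamma_{a_j}(2/\eta)^{d'(i_j)}\big[1+d'(i_j)+R_{j-1}\big]\le2\Gamma_{a_j}(4/\eta)^{d'(i_j)}R_{j-1}.
\]
It follows that $R_j\le4\Gamma_{a_j}^2(4/\eta)^{d'(i_j)}R_{j-1}$, which proves \eqref{weight}.

\emph{Step 2: lucky slots.} Take distinct components $C_1,\dots,C_m$. Let $k$ be their total number of clauses, $V$ their variable set, and $l=Kk-|V|$. At most $2l$ of their slots hold a repeated variable. Let $B$ be the set of their lucky slots with $\rho_\omega\ge1$.

The variable of a slot in $B$ is also proposed by another clause. Indeed, either it was proposed before the first ring of this slot, or this ring flipped it. In the second case it was later flipped back, because the clause went on to reach $\ell_a\ge L$. If the variable is not repeated, the other clause is light, and its slot $\omega'$ has $\rho_{\omega'}\ge1$.

Choose a representative heavy slot $\omega$ for each $i\in V$. Call $(\omega,\omega')$ a \emph{contact} if $\omega'$ is the slot of $i$ in a non-heavy clause counted by $d(i)$. We have shown that
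\[
|B|\le2l+\sum_{\rm contacts}\ind\{\omega\in B,\ \rho_{\omega'}\ge1\}.
\]
Put $\theta=(8/K)\ln(4/\eta)\le16\ln K/K$. Then
\begin{equation}\label{product}
\prod_{j=1}^mw(C_j)^4\le e^{2l-|B|}\prod_a\big(4^4e^{\theta K}\Gamma_a^8\big)\prod_{\rm contacts}(1+q_{\omega\omega'}),
\end{equation}
where $a$ runs over the $k$ clauses and
\[
q_{\omega\omega'}=\exp\big[\theta(1+\rho_{\omega'})+\ind\{\omega\in B,\ \rho_{\omega'}\ge1\}\big]-1 .
\]

\emph{Step 3: counting.} Expand the last product in \eqref{product} over sets of contacts. A term involves the $k$ heavy clauses and some number $n'$ of other clauses. On $\mathcal G$ we have $k+n'\le v+2\Lambda^2v\le N/K$.

Describe the term by \emph{links} between slots that hold the same variable. Use $l$ links for the heavy clauses, forming a tree on the slots of each variable, and one link for each chosen contact. Pin all linked slots and apply Lemma~\ref{plant}. The links form a forest, so each brings a probability at most $1/(N-K)\le2/N$. Each also pins at most two slots. Thus a link costs a factor $8/N$, and a clause a factor $n_0$.

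Let $B'$ be the set of slots of the $k$ clauses with coin $1$ and $\rho_\omega\ge1$. By the last assertion of Lemma~\ref{plant}, we may replace $B$ by $B'$ at the price of a factor $e^{k+n'}$. The $\rho_{\omega'}$ are independent, and averaging over them gives
\[
\Ex q_{\omega\omega'}\le2\theta+2\mu\ind\{\omega\in B'\}.
\]
Summed over its possible partners $\omega$, a linked slot $\omega'$ thus contributes at most $\beta=(16/N)(\theta Kk+\mu|B'|)\le1/K$. The sum over the non-heavy clauses, with the symmetry factor $1/n'!$, is then at most
\[
\exp\big\{en_0[(1+\beta)^K-1]\big\}\le\exp\big[64ec\Lambda(\theta Kk+\mu|B'|)\big]\le e^{\Lambda^2k+|B'|/2}.
\]

We next average over the clocks and coins of a heavy clause $a$. Its share $|B'_a|$ of $B'$ is binomial with mean $K(1-e^{-\mu})e^{-c}\ge\Lambda^{10}/2$. This is where $c\le(1-\epsilon)\ln K$ is used. Hence $\Ex e^{-|B'_a|}\le e^{-\Lambda^{10}/4}$. By Cauchy--Schwarz the clause contributes, besides $n_0$, at most
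\[
4^4e^{\theta K+1+\Lambda^2}\,\Ex\big[\Gamma_a^8e^{-|B_a'|/2}\big]\le K^{O(1)}e^{\Lambda^2-\Lambda^{10}/8}\le e^{-\Lambda^9}.
\]

It remains to sum over the heavy links, each of weight $8e^2/N\le60/N$. In a component of $n\le k_{\max}$ clauses they contain a spanning tree of the clauses, which can be chosen in $n^{n-2}K^{2(n-1)}$ ways. Further links contribute at most $(1+60/N)^{K^2n^2}\le e^n$. So each component gives at most
\[
\sum_{n\ge1}\frac{(n_0e^{-\Lambda^9})^n}{n!}\,n^{n-2}\Big(\frac{60K^2}N\Big)^{n-1}e^n\le\frac N{K^6}.
\]
Consequently, for every $m$,
\begin{equation}\label{moments}
\Ex\Big[\ind_{\mathcal G}\sum_{C_1,\dots,C_m\ \rm distinct}\ \prod_jw(C_j)^4\Big]\le(N/K^6)^m .
\end{equation}
The case $m=1$ shows that w.h.p.\ all $w(C)\le\sqrt N$. Now take $m=\lceil\ln N\rceil$. If in addition $\sum_Cw(C)>N/K^5$, then, since $w\ge1$, the sum in \eqref{moments} is at least $(N/K^5-m\sqrt N)^m\ge(N/2K^5)^m$. By Markov's inequality this has probability at most $(2/K)^m\le1/N$.
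\end{proof}

\subsection{D. The linear phase: proof of Theorem~\ref{linear}}
Call $i$ \emph{hot} once it has flipped or $Q_i>\epsilon/4$, and let
\[
H_t=\int_0^t\sum_{i\ \rm hot}\frac{u_i}K\,dt' .
\]
Assume the conclusions of Lemmas~\ref{degree} and~\ref{trap}, and that $E(0)\le(c+1)N/K$. All three hold w.h.p. Since $Lk_{\max}>N/K^5$, the run is not stopped by the number of heavy clauses.

We have $Q_i=K^{-1}\sum_{a\ni i}\ell_a$. A variable with $d(i)\le2\Lambda^2$ that lies in no heavy clause therefore has $Q_i\le2\Lambda^2\mu\le\epsilon/4$. So at most $F_{\max}+2v\le2\Lambda N/K$ variables become hot, and their $d(i)$ sum to at most $4\Lambda^3N/K$. Every violated clause is either initial or created by a flip, so at most $5\Lambda^3N/K$ clauses are ever violated. Treating heavy and light clauses separately, we get
\begin{equation}\label{hot}
H_T\le\frac N{K^5}+\frac{4N}{\Lambda^7K},\qquad
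\int_0^TE\,dt=\sum_a\ell_a\le\frac N{K^5}+\frac{5N}{\Lambda^7}\le\frac N2 .
\end{equation}

Let $F_t$ be the number of flips, put $\kappa=\epsilon/[8(1+2c)]$, and define
\[
X_t=\sum_{\text{flips up to }t}\big[\max(\Delta E,-1)+\kappa\big]\ \ge\ E(t)-E(0)+\kappa F_t .
\]
The drift of $X$ given $\mathcal F_t$ is the conditional expectation of its drift given the whole formula. The power series of $h$ gives $h(c\eta)/\eta\le1-\epsilon$. Also $c\eta\le1$, because $h(1)=1$, and so $(e^{c\eta}-1)/\eta\le2c$. By Lemma~\ref{cavity} and \eqref{allu}, a variable that is not hot contributes to the drift at most
\[
\frac{u_i}K\,p_{u_i}\big[(1-\epsilon)e^{\epsilon/4}-e^{-\epsilon/4}+\kappa(1+2c)e^{\epsilon/4}\big]\le0 .
\]
A hot variable contributes at most $(2/\epsilon)u_i/K$, since $d\eta^d\le1/(1-\eta)\le1/\epsilon$.

Thus $X_t\le(2/\epsilon)H_t+\mathcal M_t$, where $\mathcal M$ is the martingale part of $X$. Since $d^2\eta^d$ is bounded, the predictable quadratic variation of $\mathcal M$ is $O_\epsilon(\int E\,dt)$. Stop $\mathcal M$ also when $\int E\,dt$ reaches $N$, which by \eqref{hot} w.h.p.\ does not happen up to $T$. Chebyshev's inequality then gives $\mathcal M_T\le N/K$ w.h.p. Hence $\kappa F_T\le(c+3)N/K$, and
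\[
F_T=O_\epsilon(\ln^2K)\,N/K<F_{\max}.
\]
The only remaining reason for stopping is $E(T)=0$. The number of steps is a unit Poisson process evaluated at $\int_0^TE\,dt\le N/2$, so it is at most $N$ w.h.p. \qed

\subsection{E. The exponential phase: proof of Theorem~\ref{phase}(b)}
We follow a family of violated clauses that overlap little, and show that it tends to grow except at certain bad assignments. We then show that the search avoids the bad assignments. Avoidance of a sparse set of assignments is also the strategy of~\cite{CHH}, and the count in Step 3 is in the spirit of many-point overlap arguments~\cite{BH}.

Since $c>c_*$, by \eqref{psi} we can fix $D\ge8$ and a new constant $\kappa\in(0,1)$ such that
\begin{equation}\label{super}
\Ex\big[f(S-1)\big(S\,\ind\{S\le D/2\}-1\big)\big]\ge5\kappa .
\end{equation}
Put $\gamma=\kappa/(100D)$ and $\lambda=\kappa^2/D^2$. These constants do not depend on $K$. We use the scales
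\[
z=\lfloor NK^{-5/4}\rfloor,\quad r_0=\lceil NK^{-9/10}\rceil,\quad r=\lfloor NK^{-4/5}\rfloor,\quad n_*=NK^{-1/3},\quad m=\lceil K^{2/5}\rceil .
\]
A Hamming ball of radius $r$ has at most $\exp(NK^{-3/4})$ points. W.h.p.\ every assignment has $E\le N$, because for a fixed assignment this fails with probability at most $(ec/K)^N$.

\emph{Step 1: sparse families.} For a family $\mathcal Z$ of violated clauses let $Z_i$ be the number of members containing $i$. Call $\mathcal Z$ \emph{sparse} if $|\mathcal Z|\le z$ and it can be ordered so that each member $a$ satisfies
\[
\sum_{i\in a}K^{Z_i^{<a}/D}\le2K,
\]
where $Z_i^{<a}$ counts only earlier members. Subfamilies of sparse families are sparse. Looking at the last member that contains each variable, we find
\begin{equation}\label{sparse}
Z_i\le D+1,\qquad\sum_{i:\,Z_i\ge1}K^{Z_i/D}\le2K^{1+1/D}z\le2NK^{-1/8}.
\end{equation}
By Markov's inequality, a uniformly random violated clause can be appended to a sparse family of size less than $z$ with probability $1-O(K^{-1/8})$. There are about $cN/K\gg z$ violated clauses at $\sigma_0$. So w.h.p.\ we can start with a sparse family of size $z$.

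Say that $i$ \emph{fits} if $s_i\le D/2$, the clauses supported by $i$ pairwise share only $i$, and each of them satisfies
\[
\sum_{j\in a\setminus i:\ Z_j\ge1}K^{Z_j/D}\le K/2 .
\]
When FMS flips $i$, remove from $\mathcal Z$ the members containing $i$. If $i$ fitted, append the $s_i$ newly violated clauses. Then discard members in excess of $z$. The family stays sparse, since $K^{1/2}+K+K/2\le2K$. This bookkeeping does not affect the algorithm, and always $E\ge|\mathcal Z|$.

\emph{Step 2: the drift.} Let $\pi_i=u_i/(KE)$ be the probability of proposing $i$. Assume the conclusion of Lemma~\ref{expand}, and $E\ge z/2$. Let $A$ be a set of at most $NK^{-1/4}$ variables. Any $n$ clauses that each have at least $2\gamma K$ variables in $A$ contain at most $|A|+(1-2\gamma)Kn$ variables. So there are at most $|A|/(\gamma K)$ such clauses, and $\pi(A)\le2\gamma+|A|/(\gamma KE)$. This gives
\begin{equation}\label{spread}
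\pi(A)\le3\gamma\quad\text{if }|A|\le n_*,\qquad\qquad\pi\{i:u_i\ge2,\ Z_i\ge1\}\le3\gamma .
\end{equation}
For the second bound, use that the set has at most $Kz$ elements when $E>NK^{-11/10}$. Otherwise apply Lemma~\ref{expand} directly to the violated clauses.

Define
\[
\chi_i=f(s_i-1)\big(s_i\ind\{i\text{ fits}\}-1\big)\in[-1,D/2-1],\qquad\pi_i'=\pi_i\ind\{\pi_i\le1/n_*\}.
\]
By \eqref{spread}, $\sum_i\pi_i'\ge1-3\gamma$. Call an assignment \emph{bad} if $z/2\le E\le N$ and some sparse family has
\[
\sum_i\pi_i'(\chi_i-4\kappa)<-2\kappa .
\]
A proposal of $i$ changes $|\mathcal Z|$, before discarding, by $f(s_i-u_i)(s_i\ind\{i\text{ fits}\}-Z_i)$ on average. This is at least $\chi_i$ if $u_i=1$ or $Z_i=0$, and at least $\chi_i-2D$ otherwise. If $z/2\le E\le N$ and the assignment is not bad, the mean change is therefore at least
\begin{equation}\label{drift}
4\kappa(1-3\gamma)-2\kappa-3\gamma-6D\gamma\ge\kappa .
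\end{equation}
A flip adds at most $D/2$ members, so such a step is accepted with probability at least $2\kappa/D$.

\emph{Step 3: bad assignments are confined.} We claim that w.h.p.\ the following two statements hold.

(i) No assignment within distance $r$ of $\sigma_0$ is bad.

(ii) For every assignment $\sigma$ there is a set $A(\sigma)$ of at most $mr$ variables such that every bad assignment within distance $r$ of $\sigma$ differs from $\sigma$ in fewer than $r_0$ variables outside $A(\sigma)$.

Fix an assignment and condition on its violated clauses, with $z/2\le E\le N$. There are at most $(eN/z)^z\le e^{N/K}$ sparse families. For each of them the $\chi_i$ are independent. By \eqref{sparse} and Markov's inequality, a variable with $s_i\le D/2$ fits with probability $1-O(DK^{-1/8})$. So \eqref{super} gives $\Ex\chi_i\ge4.5\kappa$. Since $\sum_i(\pi_i')^2\le1/n_*$, Hoeffding's inequality yields
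\begin{equation}\label{hoeff}
\Prob\Big(\sum_i\pi_i'(\chi_i-4\kappa)<-\kappa\text{ for some sparse family}\Big)\le e^{N/K-2\lambda n_*}\le e^{-\lambda n_*}.
\end{equation}
A union bound over the ball proves (i).

For (ii), call $\sigma^1,\sigma^2,\dots$ a \emph{chain} around $\sigma$ if all are within distance $r$ of $\sigma$, and each $\sigma^j$ differs from $\sigma$ in at least $r_0$ variables on which its predecessors agree with $\sigma$. Let $A_j$ consist of the first $r_0$ such variables. These sets are disjoint. Fix $\sigma$ and a chain of length $m$.

Call a clause with exactly one true literal at $\sigma^j$ \emph{fresh for $j$} if it has at least three variables in $A_j$, and \emph{stale for $j$} otherwise. For $j=1,\dots,m$ in turn, reveal the clauses with at most one true literal at $\sigma^j$. A clause that is fresh for $j$ has at least two true literals at every earlier member of the chain, so it has not been examined before.

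Let $\tilde\chi_i$ be $\chi_i$ at $\sigma^j$, computed from the fresh clauses only. A random clause has about $K^{1/10}$ variables in $A_j$, so $\tilde\chi_i=\chi_i$ with probability tending to one as $K$ grows. Hence $\Ex\tilde\chi_i\ge4\kappa$, and \eqref{hoeff} holds for $\tilde\chi$ conditionally on the earlier rounds. If $\sigma^j$ is bad, then either the event in \eqref{hoeff} occurs for $\tilde\chi$, or at least $\kappa n_*/D$ clauses are stale for $j$.

Let $\Sigma$ be the number of pairs $(a,j)$ with $a$ stale for $j$. Take a non-empty set $J$ of indices. By the Chernoff bound, a random clause has at most $2|J|$ variables in $\bigcup_{j\in J}A_j$ with probability at most $\zeta^{|J|}$, where $\zeta=\exp(-K^{1/10}/2)$. So the expected number of clauses stale for all $j\in J$ is at most $cN\zeta^{|J|}$. The exponential formula for Poisson processes then gives
\[
\Ex e^\Sigma\le\exp\Big[cN\sum_{J\ne\emptyset}\big((e-1)\zeta\big)^{|J|}\Big]\le e^N .
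\]

If the whole chain is bad, one of the two alternatives occurs at least $m/2$ times. This has probability at most $(2^m+e^N)e^{-\lambda n_*m/2}$. There are at most $2^N\exp(mNK^{-3/4})$ choices of $\sigma$ and the chain, while $n_*m\ge NK^{1/15}$ and $n_*\gg NK^{-3/4}$. So w.h.p.\ there is no bad chain of length $m$. For each $\sigma$ take a maximal bad chain, and let $A(\sigma)$ be the set of variables where some member differs from $\sigma$. Maximality gives (ii).

\emph{Step 4: the run.} Fix a formula with all the properties above. Let $T$ now be the first step at which $|\mathcal Z|<z/2$ or the assignment is bad. No solution is found before $T$.

By (i) no bad assignment is met in the first $r$ steps. For $t>r$, condition on the run up to step $t-r$, and let $\sigma$ be the assignment at that step. Follow the number of variables outside $A(\sigma)$ on which the current assignment differs from $\sigma$. During the next $r$ steps, $A(\sigma)$ and the changed variables together number at most $(m+1)r\le n_*$. Before $T$ the count therefore has drift at least $2\kappa/D-6\gamma\ge\kappa/D$, by \eqref{spread}. By (ii), it must be below $r_0\le\kappa r/(2D)$ if the assignment at step $t$ is bad. Azuma's inequality shows that $T=t$ occurs for this reason with probability $e^{-\Omega(N)}$.

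Suppose instead that $|\mathcal Z|<z/2$ at step $T$. Since the last time that $|\mathcal Z|>z-D$, there has been a stretch of at least $z/[3(D+1)]$ steps with no discarding and a negative total change. By \eqref{drift} and Azuma's inequality, this has probability $e^{-\Omega(N)}$ for given endpoints of the stretch.

Both bounds are uniform in time. Summing them over all times up to $e^{bN}$, for small enough $b>0$, proves Theorem~\ref{phase}(b). \qed

\subsection{F. The energy curve: proof of Theorem~\ref{energy}}
We use the differential equation method~\cite{Wormald}. Take $\epsilon=1/2$ in Subsection B, so that $\Lambda=K^{1/40}$. The first $\tau_0N/K$ steps contain fewer than $F_{\max}$ flips. Decreasing $\delta$ if necessary, let $I\subset(0,\infty)$ be a compact interval containing the $\delta$-neighborhood of $y([0,\tau_0])$. Write $Y=KE/N$ and $\phi(d)=d\,f(d)$. The mean energy change in one step is
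\[
\frac1{NY}\sum_iu_i\,\phi(s_i-u_i).
\]
By Lemma~\ref{degree}, w.h.p.\ every visited assignment satisfies
\begin{equation}\label{cube}
\sum_{i:\,u_i>2\Lambda^2}u_i^3\le N/K^2 .
\end{equation}
These variables then contribute $O(K^{-2})$ to the mean change. The second moment of the change is also bounded independently of $N$.

For the other variables let $\psi(u,s)=u\,\phi(s-u)\ind\{u\le2\Lambda^2\}$, so that $|\psi|\le4K^{1/10}$. Fix an assignment and condition on its energy, with $Y\in I$. The $s_i$ are independent copies of $S$. The $NY$ violated slots hold independent uniform variables, conditioned to be distinct within each clause. The probability of this condition is bounded below as $N\to\infty$.

Without the condition each $u_i$ is asymptotically Poisson with mean $Y$. Moreover $\Ex[U_Y\phi(S-U_Y)]=Yg(Y)$, and the effect of the truncation vanishes as $K\to\infty$. For fixed $\delta'>0$, McDiarmid's inequality therefore gives
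\begin{equation}\label{lln}
\Big|\frac1N\sum_i\psi(u_i,s_i)-Yg(Y)\Big|\le\delta'
\end{equation}
except with probability $\exp[-\Omega(NK^{-1/5})]$, where the implied constant does not depend on $K$. Only $\exp[O(N\ln K/K)]$ assignments lie within distance $\tau_0N/K$ of $\sigma_0$. So w.h.p.\ \eqref{lln} holds at all of them with $Y\in I$.

Stop the run when \eqref{cube} or \eqref{lln} fails or $Y$ leaves $I$. Until then
\[
Y_n=Y_0+\frac KN\sum_{j<n}\big[g(Y_j)+O(\delta')\big]+\mathcal M_n ,
\]
where $\mathcal M$ is a martingale of variance $O(1/N)$. W.h.p.\ $|Y_0-c|\le\delta'$, and by Doob's inequality $\sup_n|\mathcal M_n|\le\delta'$. The function $g$ is Lipschitz on $I$, so Gronwall's inequality gives $|Y_n-y(Kn/N)|=O(\delta')$, with a constant independent of $K$. For small $\delta'$ this is less than $\delta$. In particular $Y$ does not leave $I$, and the theorem follows. \qed

\end{document}
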